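\documentclass[11pt,a4paper]{amsart}

\usepackage[utf8]{inputenc}
\usepackage[T1]{fontenc}
\usepackage{amsmath,amssymb,amsthm}
\usepackage{hyperref}

\newtheorem{innercustomthm}{Theorem}
\newenvironment{customthm}[1]
  {\renewcommand\theinnercustomthm{#1}\innercustomthm}
  {\endinnercustomthm}
\newtheorem{innercustomcor}{Corollary}
\newenvironment{customcor}[1]
  {\renewcommand\theinnercustomcor{#1}\innercustomcor}
  {\endinnercustomcor}

\newtheorem{theorem}{Theorem}[section]
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{corollary}[theorem]{Corollary}
\newtheorem{proposition}[theorem]{Proposition}
\newtheorem{problem}[theorem]{Problem}
\newtheorem{conjecture}[theorem]{Conjecture}
\numberwithin{equation}{section}

\DeclareMathOperator{\divg}{div}
\DeclareMathOperator{\tr}{tr}
\newcommand{\R}{\mathbb{R}}
\newcommand{\Sph}{\mathbb{S}}
\newcommand{\D}{\mathcal{D}}

\title[Symmetric stable cones and CMC foliations in $\R^8$]{Symmetric stable cones and CMC foliations in dimension eight}
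\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}

\begin{abstract}
We prove that a stable regular minimal hypercone in $\R^8$ whose two sides are exchanged by the antipodal map is a hyperplane. In particular, no non-flat stable regular hypercone in $\R^8$ is the zero set of a homogeneous polynomial of odd degree. We deduce a stable Bernstein theorem in $\R^8$ for properly embedded hypersurfaces of Euclidean volume growth that are symmetric about one of their points. We also answer Solomon's problem (1986) on foliations of $\R^8$ when the tangent cone at infinity of a leaf is centrally symmetric, for example algebraic. The proofs use no computer assistance.
\end{abstract}

\maketitle
\tableofcontents

\section{Introduction}

The following Bernstein problem for foliations was raised by Solomon \cite{Solomon} in 1986.

\begin{problem}\label{prob}
Let $n\le 7$, and suppose that $\R^{n+1}$ is foliated by properly embedded minimal hypersurfaces. Must the leaves be parallel hyperplanes?
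\end{problem}

For $n\le 6$ they must, because the leaves minimize area. For $n\ge 8$ the translates of the entire graph of Bombieri, De Giorgi and Giusti \cite{BDG} give a non-flat foliation. Solomon left the case $n=7$ open. In 2008, Meeks, P\'erez and Ros \cite[Conjecture 5.1]{MPR} proposed a stronger statement.

\begin{conjecture}\label{conj}
For $n\le 7$, a codimension one foliation of $\R^{n+1}$ in which each leaf has constant mean curvature (a CMC foliation) consists of parallel hyperplanes.
\end{conjecture}

The case $n=2$ is due to Meeks \cite{Meeks}. Recently, Sampaio and da Silva \cite{SS} proved that the leaves of a CMC foliation of $\R^{n+1}$ are minimal and stable for every $n$. Together with the stable Bernstein theorem, whose last case was settled by Hong, Li and Wang \cite{HLW}, this gives Conjecture \ref{conj} for $n\le 6$.

In $\R^8$ the stable Bernstein theorem is false, and one needs information on stable cones. The known non-flat regular ones are quadratic. In terms of the first Jacobi eigenvalue of the link, a non-flat stable cone lies within $1/4$ of the quadratic ones \cite{Simons}. Cui and Wang \cite{CW} and Dimler \cite{Dimler} proved that non-quadratic cones are separated from the quadratic ones by some positive gap, but their results do not reach the value $1/4$ needed to conclude instability. According to \cite[footnote 4]{Dimler}, Halavati, Lihn and Spolaor have announced that all non-flat \emph{area-minimizing} hypercones in $\R^8$ are quadratic. Their proof is described there as computer-assisted and awaiting independent verification; we know it only through this report.

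In this article we obtain a restriction that holds on the whole stable range, with no minimizing hypothesis.

\begin{customthm}{\ref*{thm:cone}}
Let $C\subset\R^8$ be a stable regular minimal hypercone that is not a hyperplane. Then there is a nonzero trace-free symmetric matrix $P$ such that every $g\in O(8)$ with $gC=C$ satisfies $gPg^{-1}=P$ if $g$ preserves the sides of $C$, and $gPg^{-1}=-P$ if $g$ exchanges them. In particular:
\begin{enumerate}
\item[(a)] if $C=-C$, then the antipodal map preserves each side of $C$;
\item[(b)] $C$ is not the zero set of a homogeneous polynomial of odd degree;
\item[(c)] the side-preserving symmetries of $C$ act reducibly on $\R^8$.
\end{enumerate}
\end{customthm}

Some restriction on the dimension is necessary, since Cartan's cubic cone in $\R^{14}$ minimizes area \cite{FK}. The first consequence is a stable Bernstein theorem in the critical dimension.

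\begin{customcor}{\ref*{cor:stable}}
Let $M\subset\R^8$ be a connected, properly embedded, stable minimal hypersurface with Euclidean volume growth. If $M$ is symmetric about one of its points, then $M$ is a hyperplane.
\end{customcor}

The centre has to lie on $M$, as the Hardt--Simon smoothings of the Simons cone are symmetric about the origin. For foliations and graphs we obtain the following.

\begin{customthm}{\ref*{thm:fol}}
Let $\mathfrak F$ be a CMC foliation of $\R^8$ with properly embedded leaves. Suppose that a tangent cone at infinity $C$ of some leaf is invariant under a nontrivial finite subgroup of $O(8)$ acting freely on $\Sph^7$; for example, suppose that $C=-C$. Then $\mathfrak F$ consists of parallel hyperplanes.
\end{customthm}

\begin{customcor}{\ref*{cor:graph}}
Every odd solution $u\colon\R^8\to\R$ of the minimal surface equation is linear.
\end{customcor}

The condition $C=-C$ holds if the leaf has a centre of symmetry, or if $C$ is the zero set of a homogeneous polynomial.

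These results fall short of Conjecture \ref{conj} for $n=7$: we treat neither cones without symmetry nor non-proper leaves. Theorem \ref{thm:fol} and Corollary \ref{cor:graph} involve only area-minimizing cones, so they would also follow from the announced classification, which would make the symmetry hypothesis of Theorem \ref{thm:fol} automatic. Theorem \ref{thm:cone} and Corollary \ref{cor:stable} assume only stability and are not covered by that announcement.

The proof applies the eigenvalue estimate of Choi and Wang \cite{ChoiWang} to a matrix-valued function on the link that is constant for quadratic cones. Such a function, and this use of \cite{ChoiWang}, appear in the compactness argument of Cui and Wang \cite{CW}, and Lemma \ref{lem:stab} below is a case of their Lemma 2.1. What allows us to cover the stable range is a weighted form of an identity of Peng and Terng \cite{PT}, in which the lower-order terms cancel (Lemma \ref{lem:PT}), together with the pointwise inequality of Proposition \ref{prop:point}.

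\section{Preliminaries}

\subsection{Setting and notation}

Foliations are smooth and have connected leaves. A \emph{regular minimal hypercone} in $\R^8$ is the cone $C$ over a smooth closed embedded minimal hypersurface $\Sigma^6\subset\Sph^7$, its link. The link is connected \cite{Frankel}, so $\R^8\setminus C$ has two components, the \emph{sides} of $C$.

Until the end of Section \ref{sec:key}, $C$ is stable and is not a hyperplane. Integrals are taken over $\Sigma$, with its volume measure \emph{normalized to have total mass one}. We write $x$ for the position vector, $\nu$ for a unit normal of $\Sigma$ in $\Sph^7$, $\nabla$ for the connection of $\Sigma$, and $A=-d\nu$ for the shape operator. Norms of tensors and matrices are Hilbert--Schmidt norms. We put
\begin{align*}
S&:=|A|^2, & f_j&:=\tr A^j, & \tau&:=f_3/S,\\
s&:=\int S, & E&:=A^2-\tau A-\tfrac S6I, & \D&:=|\nabla A|^2-|\nabla|A||^2 .
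\end{align*}
Since $\Sigma$ is real analytic and $A\not\equiv0$, the set $\{A=0\}$ has measure zero. We set $\tau=0$ there. Both $|A|$ and $\tau$ are Lipschitz, being positively homogeneous functions of $A$ of degree one that are smooth for $A\neq0$. The tensor $E$ is orthogonal to $I$ and to $A$, so
\begin{equation}\label{eq:E}
|E|^2=f_4-\frac{f_3^2}{S}-\frac{S^2}{6}.
\end{equation}

At a given point we use an orthonormal basis $e_1,\dots,e_6$ with $Ae_i=k_ie_i$. The components of $\nabla A$ and $\nabla^2A$ are denoted by $h_{ijl}$ and $h_{ijlm}$. By the Codazzi equation and minimality, $h_{ijl}$ is symmetric and trace-free.

We use three classical facts. Simons' identity \cite{Simons} is
\begin{equation}\label{eq:simons}
\tfrac12\Delta S=|\nabla A|^2+S(6-S),\qquad\text{so that}\qquad \int S^2=6s+\int|\nabla A|^2 .
\end{equation}
By \cite[Section 6]{Simons}, stability of $C$ means that every Lipschitz function $f$ on $\Sigma$ satisfies
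\begin{equation}\label{eq:stab}
\int Sf^2\le\int|\nabla f|^2+\frac{25}{4}\int f^2 .
\end{equation}
Finally, the first nonzero Laplace eigenvalue of a closed embedded minimal hypersurface of $\Sph^{m+1}$ is at least $m/2$ \cite{ChoiWang}. Hence
\begin{equation}\label{eq:CW}
\int|\nabla f|^2\ge3\Big(\int f^2-\Big(\int f\Big)^2\Big).
\end{equation}

\subsection{Preliminary identities}

Define
\[
\mathcal A:=\sum_{i,j,l}k_i^2h_{ijl}^2,\qquad
\mathcal B:=\sum_{i,j,l}k_ik_jh_{ijl}^2,\qquad
X:=\tfrac13A\nabla f_3-\tfrac12A^2\nabla S,
\]
and, on $\{A\ne0\}$,
\begin{equation}\label{eq:Phi}
\Phi:=\frac{\mathcal A-2\mathcal B}{S}+|\nabla|A||^2+\frac{\langle X,\nabla S\rangle}{S^2}-\frac16|\nabla A|^2 .
\end{equation}
The integral of formula \eqref{eq:divX} below is the identity of Peng and Terng \cite{PT}. We integrate it against $1/S$ instead.

\begin{lemma}\label{lem:PT}
$\displaystyle\int|E|^2=\int\Phi$.
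\end{lemma}

\begin{proof}
We have $\divg A=0$ and $\divg A^2=\frac12\nabla S$. Moreover,
\begin{align*}
\tfrac13\nabla^2f_3(e_p,e_p)&=\sum_ik_i^2h_{iipp}+2\sum_{i,j}k_ih_{ijp}^2,\\
\tfrac12\nabla^2S(e_p,e_p)&=\sum_ik_ih_{iipp}+\sum_{i,j}h_{ijp}^2 .
\end{align*}
Therefore
\[
\divg X=\sum_{i,p}k_ik_p(k_i-k_p)h_{iipp}+2\mathcal B-\mathcal A-\tfrac14|\nabla S|^2 .
\]
The Ricci identity and the Gauss equation give $h_{iipp}-h_{ppii}=(k_i-k_p)(1+k_ik_p)$. Since $\sum k_i=0$, the first sum equals
\[
\frac12\sum_{i,p}k_ik_p(k_i-k_p)^2(1+k_ik_p)=Sf_4-f_3^2-S^2 .
\]
Thus
\begin{equation}\label{eq:divX}
\divg X=Sf_4-f_3^2-S^2-(\mathcal A-2\mathcal B)-\tfrac14|\nabla S|^2 .
\end{equation}
For $\delta>0$, the divergence theorem applied to $X/(S+\delta)$ yields
\[
\int\frac{\divg X}{S+\delta}=\int\frac{\langle X,\nabla S\rangle}{(S+\delta)^2}.
\]
There is a constant $K$, depending on $\Sigma$, with $|\divg X|\le KS$ and $|\langle X,\nabla S\rangle|\le KS^2$. We may therefore let $\delta\to0$ by dominated convergence, and we get
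\[
\int\Big(f_4-\frac{f_3^2}{S}-S\Big)=\int\Big(\Phi+\frac16|\nabla A|^2\Big).
\]
By \eqref{eq:simons}, $\int(S-S^2/6)=-\frac16\int|\nabla A|^2$. Adding the two identities and using \eqref{eq:E} proves the lemma.
\end{proof}

We regard endomorphisms of $T_x\Sigma$ as $8\times8$ matrices that vanish on $x$ and $\nu$, and we write $v\odot w:=v\otimes w+w\otimes v$. Consider the Lipschitz field of symmetric matrices
\begin{equation}\label{eq:Q}
Q:=A-x\odot\nu+\tau\,\nu\otimes\nu .
\end{equation}
Apart from the choice of $\tau$, this is the field in \cite[Lemma 2.3]{CW}.

\begin{lemma}\label{lem:Q}
We have $\tr Q=\tau$, $|Q|^2=S+2+\tau^2$ and, on $\{A\neq0\}$,
\[
|dQ|^2=|\nabla A|^2+2|E|^2+\tfrac13(S-6)^2+|\nabla\tau|^2 .
\]
\end{lemma}

\begin{proof}
The first two formulas are immediate. For $v$ tangent to $\Sigma$, the Gauss and Weingarten formulas give
\begin{align*}
dA(v)&=\nabla_vA+(A^2v)\odot\nu-(Av)\odot x,\\
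d(x\odot\nu)(v)&=v\odot\nu-(Av)\odot x,\\
d(\nu\otimes\nu)(v)&=-(Av)\odot\nu .
\end{align*}
Consequently,
\[
dQ(v)=\nabla_vA+\big((A^2-\tau A-I)v\big)\odot\nu+v(\tau)\,\nu\otimes\nu ,
\]
and these three terms are mutually orthogonal. On $T_x\Sigma$ we have $A^2-\tau A-I=E+\frac{S-6}{6}I$, whose squared norm is $|E|^2+\frac16(S-6)^2$. Summing over $v=e_1,\dots,e_6$ completes the proof.
\end{proof}

\section{Key results}\label{sec:key}

In this section we show that $Q$ oscillates too little for its mean to be a multiple of the identity.

\subsection{A pointwise inequality}

Stability controls the integral of $\D$, so we compare all the gradient terms with $\D$. The first inequality below is the refined Kato inequality of Schoen, Simon and Yau \cite{SSY}.

\begin{proposition}\label{prop:point}
At every point where $A\ne0$, we have $|\nabla A|^2\le4\D$ and
\begin{equation}\label{eq:point}
\tfrac43|\nabla A|^2+2\Phi+|\nabla\tau|^2\le13\,\D .
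\end{equation}
\end{proposition}

\begin{proof}
Put $u_i:=k_i/|A|$ and $\gamma:=\sum u_i^3$. Since $\sum u_i=0$ and $\sum u_i^2=1$, we have $u_i^2\le5/6$ for every $i$.

Each of $|\nabla A|^2$, $\D$, $\Phi$ and $|\nabla\tau|^2$ is a quadratic form in $\nabla A$. It is the sum of a form in the components $h_{ijl}$ with three distinct indices and of six further forms, the $p$-th of which involves only $h_{11p},\dots,h_{66p}$. We prove both inequalities for each of these seven blocks, using the symmetrized expression
\begin{equation}\label{eq:sym}
\frac{\mathcal A-2\mathcal B}{S}=\frac13\sum_{i,j,l}\Big(2(u_i^2+u_j^2+u_l^2)-(u_i+u_j+u_l)^2\Big)h_{ijl}^2 .
\end{equation}

\smallskip
\emph{Three distinct indices.} Let $W$ be the sum of $h_{ijl}^2$ over ordered triples of distinct indices. This block contributes $W$ to $|\nabla A|^2$ and to $\D$, and nothing to $|\nabla\tau|^2$. By \eqref{eq:sym}, it contributes at most $(\frac23-\frac16)W=\frac12W$ to $\Phi$. Both inequalities hold for it, because $\frac43+1\le13$.

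\smallskip
\emph{The $p$-th block.} Fix $p$ and write
\begin{gather*}
t:=u_p,\qquad y_i:=h_{iip},\qquad \ell:=\sum_iu_iy_i,\qquad z_i:=y_i-\ell u_i,\\
Y:=\sum_{i\ne p}y_i^2,\qquad Z:=\sum_iz_i^2 .
\end{gather*}
Then $\ell=e_p(|A|)$ and $\sum y_i=\sum z_i=\sum u_iz_i=0$. Hence
\begin{equation}\label{eq:yz}
y_p^2\le5Y,\qquad \ell^2=y_p^2+Y-Z\le6Y-Z .
\end{equation}
The contributions of this block to $|\nabla A|^2$ and $\D$ are, respectively,
\begin{equation}\label{eq:Tp}
T_p=y_p^2+3Y\le8Y,\qquad \D_p=T_p-\ell^2=2Y+Z .
\end{equation}
In particular $T_p\le4\D_p$.

We next estimate the contribution $\Phi_p$ to $\Phi$. We have $e_p(S)=2|A|\ell$ and
\[
\langle X,e_p\rangle=|A|^3\,t\Big(\sum_iu_i^2y_i-t\ell\Big).
\]
So \eqref{eq:Phi} and \eqref{eq:sym} give
\[
\Phi_p=-t^2y_p^2+\sum_{i\ne p}(t^2-4tu_i)y_i^2+(1-2t^2)\ell^2+2t\ell\sum_iu_i^2y_i-\frac{y_p^2+3Y}{6}.
\]
Substitute $\ell^2=y_p^2+Y-Z$ in the third term and $\ell u_i=y_i-z_i$ in the fourth. The result is
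\begin{equation}\label{eq:Phip}
\begin{aligned}
\Phi_p={}&\Big(\frac56-t^2\Big)y_p^2+\sum_{i\ne p}\Big(\frac12-t^2-2tu_i\Big)y_i^2\\
&-2t\sum_iu_iy_iz_i-(1-2t^2)Z .
\end{aligned}
\end{equation}
The first term is at most $(\frac{25}6-5t^2)Y$, by \eqref{eq:yz} and $t^2\le\frac56$. For $i\neq p$ we have $-2tu_i\le t^2+u_i^2\le1$, so the second term is at most $(\frac32-t^2)Y$. Since $\sum_iy_i^2\le6Y$, the third term is at most
\[
2|t|\sqrt{5/6}\,\sqrt{6Y}\sqrt Z\le6t^2Y+\tfrac56Z .
\]
Adding these bounds, we find
\begin{equation}\label{eq:Phibound}
\Phi_p\le\frac{17}3Y+\Big(2t^2-\frac16\Big)Z\le\frac{17}3Y+\frac32Z .
\end{equation}

It remains to estimate $e_p(\tau)$. Put $\eta_i:=u_i^2-\gamma u_i-\frac16$. Differentiating $\tau=f_3/S$ and using $\sum z_i=\sum u_iz_i=0$, we obtain
\[
e_p(\tau)=3\sum_iu_i^2y_i-2\gamma\ell=3\sum_i\eta_iz_i+\gamma\ell .
\]
Moreover, $\sum\eta_i^2+\gamma^2=\sum u_i^4-\frac16\le\frac56-\frac16=\frac23$. By the Cauchy--Schwarz inequality and \eqref{eq:yz},
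\begin{equation}\label{eq:taubound}
e_p(\tau)^2\le\frac23(9Z+\ell^2)\le4Y+\frac{16}3Z .
\end{equation}

Combining \eqref{eq:Tp}, \eqref{eq:Phibound} and \eqref{eq:taubound}, we conclude that
\begin{align*}
\frac43T_p+2\Phi_p+e_p(\tau)^2
&\le\Big(\frac{32}3+\frac{34}3+4\Big)Y+\Big(3+\frac{16}3\Big)Z\\
&=26Y+\frac{25}3Z\le13\,\D_p . \qedhere
\end{align*}
\end{proof}

\subsection{Consequences of stability}

The next lemma is contained in \cite[Lemma 2.1]{CW}. We include its short proof because the constants matter.

\begin{lemma}\label{lem:stab}
We have $\displaystyle\int\D\le\frac s4$ and $\displaystyle s\ge\frac{27}{7}$.
\end{lemma}

\begin{proof}
The first inequality follows from \eqref{eq:stab} with $f=|A|$ and from \eqref{eq:simons}. Since $|\nabla A|^2\le4\D$, it implies
\[
\int S^2\le7s,\qquad\int|\nabla|A||^2\le3\int\D\le\frac{3s}4 .
\]
Now \eqref{eq:CW} with $f=|A|$ gives $\big(\int|A|\big)^2\ge3s/4$.

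For $\delta>0$, Simons' identity and $|\nabla S|^2\le4S|\nabla A|^2$ give
\[
\Delta\sqrt{S+\delta}\ge\frac{S(6-S)}{\sqrt{S+\delta}} .
\]
Integrating and letting $\delta\to0$, we get $6\int|A|\le\int|A|^3$. Therefore
\[
27s\le36\Big(\int|A|\Big)^2\le\Big(\int|A|^3\Big)^2\le s\int S^2\le7s^2 .
\]
Since $s>0$, the second inequality follows.
\end{proof}

\subsection{The integral inequality}

\begin{proposition}\label{prop:P}
Let $P$ be the trace-free part of the matrix $\int Q$. Then $|P|^2\ge\frac14$.
\end{proposition}

\begin{proof}
By \eqref{eq:simons}, $\int(S-6)^2=\int|\nabla A|^2-6s+36$. Lemmas \ref{lem:PT} and \ref{lem:Q} then give
\[
\int|dQ|^2=\int\Big(\frac43|\nabla A|^2+2\Phi+|\nabla\tau|^2\Big)-2s+12 .
\]
By Proposition \ref{prop:point} and Lemma \ref{lem:stab},
\begin{equation}\label{eq:upper}
\int|dQ|^2\le\frac{13}4s-2s+12=\frac54s+12 .
\end{equation}
On the other hand, $\tr Q=\tau$ implies
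\[
\Big|\int Q\Big|^2=|P|^2+\frac18\Big(\int\tau\Big)^2\le|P|^2+\int\tau^2 .
\]
Applying \eqref{eq:CW} to each entry of $Q$, we obtain
\begin{equation}\label{eq:lower}
\int|dQ|^2\ge3\Big(\int|Q|^2-\Big|\int Q\Big|^2\Big)\ge3\big(s+2-|P|^2\big).
\end{equation}
From \eqref{eq:upper}, \eqref{eq:lower} and $s\ge27/7$ it follows that
\[
3|P|^2\ge\frac74s-6\ge\frac{27}4-6=\frac34 . \qedhere
\]
\end{proof}

\section{Proofs of the main results}

\subsection{Stable cones and stable hypersurfaces}

\begin{theorem}\label{thm:cone}
Let $C\subset\R^8$ be a stable regular minimal hypercone that is not a hyperplane. Then there is a nonzero trace-free symmetric matrix $P$ such that every $g\in O(8)$ with $gC=C$ satisfies $gPg^{-1}=P$ if $g$ preserves the sides of $C$, and $gPg^{-1}=-P$ if $g$ exchanges them. In particular:
\begin{enumerate}
\item[(a)] if $C=-C$, then the antipodal map preserves each side of $C$;
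\item[(b)] $C$ is not the zero set of a homogeneous polynomial of odd degree;
\item[(c)] the side-preserving symmetries of $C$ act reducibly on $\R^8$.
\end{enumerate}
\end{theorem}

\begin{proof}
Let $P\ne0$ be the matrix of Proposition \ref{prop:P}. If $gC=C$, then $\nu(gx)=\varepsilon\,g\nu(x)$, where $\varepsilon=1$ if $g$ preserves the sides and $\varepsilon=-1$ otherwise. Hence $A(gx)=\varepsilon\,gA(x)g^{-1}$ and $\tau(gx)=\varepsilon\tau(x)$. By \eqref{eq:Q},
\[
Q(gx)=\varepsilon\,gQ(x)g^{-1}.
\]
Integrating and taking trace-free parts gives $P=\varepsilon\,gPg^{-1}$.

For $g=-I$ this forces $\varepsilon=1$, which is (a). Suppose that $C$ is the zero set of a homogeneous polynomial $F$ of odd degree. Then $C=-C$, the sign of $F$ is constant on each side, and $F(-x)=-F(x)$. So $-I$ exchanges the sides, contradicting (a). This proves (b). Finally, $P$ has at least two distinct eigenvalues, and its eigenspaces are invariant under the side-preserving symmetries. This proves (c).
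\end{proof}

\begin{corollary}\label{cor:stable}
Let $M\subset\R^8$ be a connected, properly embedded, stable minimal hypersurface with Euclidean volume growth. If $M$ is symmetric about one of its points, then $M$ is a hyperplane.
\end{corollary}

\begin{proof}
We use the following theorem of Schoen and Simon \cite{SchoenSimon}. A sequence of properly embedded stable minimal hypersurfaces in $\R^8$ with locally uniformly bounded area has a subsequence converging as varifolds. The limit is a stable embedded minimal hypersurface away from a singular set of Hausdorff dimension zero. Near its regular points the convergence is smooth, with finite multiplicity.

We may assume that $0\in M=-M$. Being properly embedded, $M$ has a unit normal $N$. Since $M$ is connected, $N(-x)=\pm N(x)$ with a fixed sign, and evaluation at $0$ shows that $N$ is even.

By the theorem just quoted and the monotonicity formula, there are $R_j\to\infty$ such that $M_j:=R_j^{-1}M$ converges to a multiple of a stable regular minimal hypercone $C$. Clearly $C=-C$.

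Suppose that $C$ is not a hyperplane. By Theorem \ref{thm:cone}(a), $-I$ preserves the signed distance to $C$, and the unit normal of $C$ is odd. For large $j$, the part of $M_j$ lying over $C\cap\{1\le|x|\le2\}$ is a finite union of normal graphs, ordered by height. The map $-I$ carries the highest graph to itself. The unit normal of this graph is close to that of $C$, up to a fixed sign, so it cannot be even. This is a contradiction.

Thus $C$ is a hyperplane, and the convergence is smooth near the origin as well. For each $x\in M$, the numbers $R_j|A_M|(x)=|A_{M_j}|(x/R_j)$ are therefore bounded. Hence $A_M\equiv0$.
\end{proof}

\subsection{Problem \ref{prob} for symmetric cones}

We need the Hardt--Simon foliation. The following statement is \cite[Theorem 2.1]{HS}, combined with the strict maximum principle of \cite{SimonMax}.

\begin{lemma}\label{lem:HS}
Let $C\subset\R^8$ be a non-flat area-minimizing regular hypercone with sides $U_+$ and $U_-$. Each $U_\pm$ contains a unique smooth area-minimizing boundary $\Gamma_\pm$ at distance one from the origin. The dilates $\lambda\Gamma_\pm$, $\lambda>0$, foliate $U_\pm$, and they converge to $C$ smoothly away from the origin as $\lambda\to0$. Every nonempty area-minimizing boundary contained in $\overline{U_\pm}$ is either $C$ or one of these dilates.
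\end{lemma}

Orient $C$ towards $U_+$, the hypersurfaces $\lambda\Gamma_+$ away from $C$, and the hypersurfaces $\lambda\Gamma_-$ towards $C$. Their unit normals form a continuous map
\[
N_C\colon\R^8\setminus\{0\}\to\Sph^7 .
\]
By uniqueness, $N_C(gx)=gN_C(x)$ for every side-preserving symmetry $g$ of $C$.

The idea that a smooth foliation restricts the topology of the cone at infinity is due to Solomon \cite{Solomon}. We prove the form of it that we need.

\begin{lemma}\label{lem:degree}
Let $\mathfrak F$ be a foliation of $\R^8$ by properly embedded minimal hypersurfaces, and let $C$ be a tangent cone at infinity of a leaf $L$. Then $C$ is an area-minimizing regular hypercone. If $C$ is a hyperplane, then $\mathfrak F$ consists of parallel hyperplanes. Otherwise, $N_C|_{\Sph^7}$ is null-homotopic.
\end{lemma}

\begin{proof}
Since $\R^8$ is simply connected, $\mathfrak F$ has a smooth unit normal field $N$, and $\divg N=0$. Each leaf separates $\R^8$ and is calibrated by $N$, so it is an area-minimizing boundary. By the compactness and regularity theory of such boundaries \cite{Giusti}, $C=\lim R_j^{-1}L$ is an area-minimizing regular hypercone of multiplicity one. The convergence also holds locally in the Hausdorff distance.

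If $C$ is a hyperplane, then so is $L$, by the monotonicity formula. Any other leaf $L'$ then lies in a half-space. Some nonzero linear function is therefore nonnegative on the link of a tangent cone at infinity of $L'$. Linear functions have mean zero on this link, so the link is an equator. Hence $L'$ is a hyperplane, necessarily parallel to $L$.

Suppose now that $C$ is not a hyperplane, and put $N_j(x):=N(R_jx)$. We claim that
\begin{equation}\label{eq:conv}
|\langle N_j,N_C\rangle|\to1\qquad\text{uniformly on }\Sph^7 .
\end{equation}
It suffices to consider points $x_j\to x$ in $\Sph^7$ and to argue along subsequences. Let $L_j$ be the leaf through $R_jx_j$, rescaled by $R_j^{-1}$. A subsequence of $L_j$ converges to an area-minimizing boundary $L_\infty$ through $x$. Each $L_j$ lies in the closure of one side of $R_j^{-1}L$, so $L_\infty$ lies in $\overline{U_+}$ or in $\overline{U_-}$. By Lemma \ref{lem:HS}, $L_\infty$ is the member of the Hardt--Simon foliation through $x$. It is smooth near $x$ and has multiplicity one, so the convergence is smooth there. Thus $|\langle N_j(x_j),N_C(x)\rangle|\to1$, which proves \eqref{eq:conv}.

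For large $j$ the function $\langle N_j,N_C\rangle$ has a constant sign on $\Sph^7$. So $N_C|_{\Sph^7}$ is homotopic to $N_j|_{\Sph^7}$ or to $-N_j|_{\Sph^7}$. Both of these maps extend continuously to the closed unit ball, and hence are null-homotopic.
\end{proof}

\begin{theorem}\label{thm:fol}
Let $\mathfrak F$ be a CMC foliation of $\R^8$ with properly embedded leaves. Suppose that a tangent cone at infinity $C$ of some leaf is invariant under a nontrivial finite subgroup of $O(8)$ acting freely on $\Sph^7$; for example, suppose that $C=-C$. Then $\mathfrak F$ consists of parallel hyperplanes.
\end{theorem}

\begin{proof}
The leaves of a CMC foliation of Euclidean space are minimal \cite[Theorem 4.1]{SS}, so Lemma \ref{lem:degree} applies. It is enough to show that $C$ is a hyperplane. Suppose that it is not, and choose an element $g$ of prime order in the given group.

If the order is odd, then $g$ preserves the two sides of $C$. If the order is two, then $g=-I$, because $g$ has no fixed point on $\Sph^7$. In this case $g$ preserves the sides by Theorem \ref{thm:cone}(a), since an area-minimizing cone is stable.

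In both cases $N_C\colon\Sph^7\to\Sph^7$ commutes with a free action of a nontrivial finite group. By Borsuk's theorem for free actions \cite{Dold}, such a map is not null-homotopic. This contradicts Lemma \ref{lem:degree}.
\end{proof}

\subsection{Odd entire graphs}

\begin{corollary}\label{cor:graph}
Every odd solution $u\colon\R^8\to\R$ of the minimal surface equation is linear.
\end{corollary}

\begin{proof}
Suppose that $u$ is not linear. By De Giorgi's splitting theorem (see \cite[Chapter 17]{Giusti} and \cite{SimonEntire}), a blow-down of the subgraph of $u$ has the form $U\times\R$, where $U$ is a side of a non-flat area-minimizing hypercone $C\subset\R^8$. This cone is regular and stable. The antipodal map of $\R^9$ exchanges the subgraph and the supergraph of $u$. Passing to the limit, we see that $C=-C$ and that $-U$ is the other side of $C$. This contradicts Theorem \ref{thm:cone}(a).
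\end{proof}

\end{document}
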